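\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\MS}{\mathrm{MS}}
\newcommand{\SH}{\mathrm{SH}}
\newcommand{\MGL}{\mathrm{MGL}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\Ainf}{A_{\mathrm{inf}}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\G}{\mathbb G}
\newcommand{\one}{\mathbf 1}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\bN}{\mathbf N}
\newcommand{\bP}{\mathbf P}
\newcommand{\bH}{\mathbf H}
\newcommand{\bM}{\mathbf M}
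\newcommand{\bT}{\mathbf T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\Hom}{\underline{\mathrm{Hom}}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\gen}{gen}
\DeclareMathOperator*{\colim}{colim}

\title{Twisted Hochschild homology and the Morava $K$-theory of complex varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth proper scheme over a subring of $\C$. We prove that the dimension of the Morava $K$-theory $K(h)^*(X(\C))$ is at most the dimension of the Hochschild homology of any characteristic $p$ fibre of $X$, twisted by a formal group of height $h$. In particular, elliptic Hochschild homology at a supersingular curve bounds $K(2)$-cohomology. This extends an inequality of Bhatt--Morrow--Scholze to all finite chromatic heights. The proof constructs a prismatic form of Morava $K$-theory which specializes to both sides. Its starting point is that Nygaard-filtered prismatic cohomology is the completion of syntomic cohomology at a single dualizable motive.
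\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Moulinos, Robalo and To\"en \cite{MRT} attach to each one-dimensional commutative formal group $\G$ a variant $\HH^{\G}$ of Hochschild homology, in which the circle is replaced by the classifying stack of the Cartier dual of $\G$. The multiplicative and additive groups give back Hochschild homology and Hodge cohomology. Scherotzke, Sibilla and Tomasini \cite{SST} relate the case of an elliptic formal group to the elliptic Hochschild homology of \cite{ST}, and assemble these theories into TMF-Hochschild homology. The names express an expectation: $\HH^\G$ should be related to the topological cohomology theory with the same formal group. Relations of this kind are known with complex coefficients, notably for quotient stacks \cite{ST,BK}. In characteristic zero, however, all formal groups are isomorphic, so for schemes such results cannot detect the twist.

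The goal of this article is to prove a relation in characteristic $p$, where the twist matters. The model is the theorem of Bhatt, Morrow and Scholze \cite{BMS1} that the mod $p$ cohomology of a smooth proper complex variety is bounded by the de Rham cohomology, hence by the Hodge cohomology, of a good reduction. This is a statement about the additive formal group. We show that for every finite height $h$, Morava $K$-theory $K(h)$ is bounded in the same way by $\HH^\G$, with $\G$ of height $h$. As in \cite{BMS1}, the inequality comes from a family of cohomology theories joining the two sides.

\subsection*{Our results}
Let $V_0$ be a complete discrete valuation ring of mixed characteristic $(0,p)$ with countable residue field. Let $C$ be an algebraic closure of its fraction field, and let $V\subset C$ be the integral closure of $V_0$. We fix a field isomorphism $C\cong\C$. The $p$-completion $O$ of $V$ is perfectoid. We write $O^\flat$ for its tilt, $C^\flat$ for the fraction field of $O^\flat$, and $\xi$ for a generator of the kernel of $\Ainf=W(O^\flat)\to O$.

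Let $\MS_V$ be the category of non-$\mathbb A^1$-invariant motivic spectra \cite{AHI}. Syntomic cohomology and Nygaard-filtered prismatic cohomology are represented in it by ring spectra $\bZ$ and $\bN$. Our first result recovers the second from the first, in a way that makes sense for other coefficients.

\begin{mainthm}\label{A}
There is a dualizable object $W\in\MS_V$, built from an isogeny of elliptic curves, such that $\bZ\to\bN$ is the Bousfield localization at $W$.
\end{mainthm}

Applying this localization to the nearby cycles of motivic Morava $K$-theory produces the family we need. Let $F$ be the $p$-typical formal group law over $\Z_{(p)}$ with $v_h=1$ and $v_i=0$ for $i\ne h$.

\begin{mainthm}\label{B}
There is a spectrum-valued cohomology theory $\cK$ on smooth $V$-schemes, with natural operators which make $\pi_*\cK(X)$ a graded module over
\[O^\flat[\sigma,t]/(\sigma t-\xi),\qquad |\sigma|=2,\quad |t|=-2,\]
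and with the following properties.
\begin{enumerate}
\item There is an equivalence $\cK(X)/(\sigma,t)\simeq\HH^F(X_{V/p})$. It is $O^\flat$-linear on homotopy groups, and natural on schemes of any bounded dimension.
\item If $X$ is proper, then $\pi_m\cK(X)$ is a finitely presented $O^\flat$-module. Its rank is the dimension over $K(h)_*$ of the part of $K(h)^*(X(\C))$ in degrees of the same parity as $m$.
\end{enumerate}
\end{mainthm}

Our main theorem follows by semicontinuity.

\begin{mainthm}\label{C}
Let $X$ be a smooth proper scheme over a subring $R\subset\C$, let $R\to k$ be a homomorphism to a field of characteristic $p$, and let $\G$ be a formal group over $k$ of dimension one and finite height $h$. Then
\[
\dim_{K(h)_*}K(h)^{\mathrm{ev}}(X(\C))\le\dim_k\HH^\G_{\mathrm{ev}}(X_k),\qquad
\dim_{K(h)_*}K(h)^{\mathrm{odd}}(X(\C))\le\dim_k\HH^\G_{\mathrm{odd}}(X_k).
\]
If $\dim_k\HH_*^\G(X_k)$ equals the sum of the Betti numbers of $X(\C)$, then the Morava $E$-theory $E_h^*(X(\C))$ is a free $E_h^*$-module.
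\end{mainthm}

There is no restriction on $p$, on ramification, or on the dimension of $X$. Taking for $\G$ the formal group of an elliptic curve, we find that elliptic Hochschild homology bounds $K(1)$-cohomology at ordinary curves and $K(2)$-cohomology at supersingular curves. For every $h$, the upper bound can be strictly smaller than the dimension of Hodge cohomology (Remark \ref{strict}).

The idea of a prismatic stable homotopy theory is due to Lurie; see the account of Carmeli and Feng \cite{CF}. Following Lurie and Mathew, they define syntomic cohomology with coefficients in a motivic spectrum by nearby cycles, and they approximate Lurie's conjectural category over a field of characteristic $p$. Proposition \ref{nearby} is their construction, and Annala--Elmanto \cite{AE} use a related one. The contribution here is to pass from syntomic to prismatic coefficients over $V$, and to identify the Hodge specialization. Bouaziz and Khan \cite{BK} refer to a text of Lurie in which the twisted loop spaces also occur. We have not seen it, and a link such as Theorem \ref{B}(1) may be anticipated there.

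At height one, the role of $\cK$ is played by $\mathrm{TC}^-$, and comparisons with $K$-theory come from \cite{BMS2}; see also \cite{Ma}. We know of no earlier form of Theorem \ref{C} for $h\geq2$. Two other ideas are borrowed. Converting a dimension gap into a vanishing statement by an idempotent of a symmetric group is J.~Smith's device \cite[Appendix C]{Ra}, used in this spirit by Kuhn and Lloyd \cite{KL}. The degeneration of a twisted circle to the additive one comes from \cite{MRT,Mo}.

\subsection{Future work}
The equivalence in Theorem \ref{B}(1) is additive and depends on a choice. We do not prove a multiplicative version for algebraic cobordism, nor do we identify $\cK(X)/\sigma$ with a twisted negative cyclic homology, although we expect both. We also treat only schemes. An extension to quotient stacks would be an integral counterpart of the comparisons in \cite{ST,BK}.

\section{Prismatic coefficients}

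\subsection{Motivic spectra and nearby cycles}
Smooth schemes are of finite presentation, and $\widehat Y$ is the $p$-completion of $Y$. Except in Theorem \ref{C} and its proof, $k$ is the residue field of $V$. For a motivic spectrum $E$ we write $E(Y)$ for the mapping spectrum from $\Sigma^\infty_+Y$ to $E$. We put $E^Y=\Hom(\Sigma^\infty_+Y,E)$ and $E^{a,n}(Y)=\pi_0(\Sigma^{a,n}E)(Y)$. Smooth projective schemes are dualizable in $\MS_V$ \cite[Theorem 1.1]{AHI}.

We use the following facts from \cite{BMS1,BMS2,BL}; see \cite[\S6]{AHI} for representability. Here $\widehat\Delta$ is Nygaard-completed absolute prismatic cohomology.
\begin{enumerate}
\item[(P1)] There are commutative algebras $\bZ,\bN,\bP,\bH$ in $\MS_V$ whose groups in bidegree $(a,n)$ are, respectively,
\[H^a(\widehat Y,\Z_p(n)),\quad H^a(\widehat Y,\mathcal N^{\ge n}\widehat\Delta\{n\}),\quad H^a(\widehat Y,\widehat\Delta\{n\}),\quad H^{a-n}(\widehat Y,\Omega^n_{\widehat Y/O}).\]
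There are algebra maps $\bZ\to\bN\to\bH$ compatible with first Chern classes, and a fibre sequence $\bZ\to\bN\to\bP$.
\item[(P2)] We have $\bN^{*,*}(V)=\Ainf[\sigma,t]/(\sigma t-\xi)$, with $\sigma$ in bidegree $(0,1)$ and $t$ in bidegree $(0,-1)$. The spectrum $\bN$ is $(p,t)$-complete, $\bN/t$ is an $\bN$-algebra, and $\bN/(\sigma,t)=\bH$. For affine $Y$, the group $(\bN/t)^{a,n}(Y)$ vanishes unless $0\le a\le n$, and $(\bN/t)^{0,0}(Y)=\cO(\widehat Y)$.
\item[(P3)] For proper $Y$, the complex $\bP(Y)$ is perfect over $\Ainf$, with fibre $R\Gamma_{\mathrm{dR}}(Y_k)$ at the closed point. The K\"unneth formula holds for the product of $Y$ with any smooth scheme.
\item[(P4)] The multiplicative \'etale comparison map \cite[Theorem 8.5.1]{BL} identifies $\Z/p^m(n)$ with the truncated nearby cycles $\tau^{\le n}R\psi\,\mu_{p^m}^{\otimes n}$; see \cite[Theorem 10.1]{BMS2} and \cite[Theorem 1.8]{BM}. For proper $Y$ there is an isomorphism, compatible with the maps from syntomic cohomology,
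\[H^a(\widehat Y,\widehat\Delta\{n\}/p)\otimes_{O^\flat}C^\flat\cong H^a_{\text{\'et}}(Y_C,\mu_p^{\otimes n})\otimes_{\mathbb F_p}C^\flat .\]
\end{enumerate}

Objects of the Morel--Voevodsky category $\SH(C)$, the group $\Z$ of coefficients and the Lazard ring $\mathbb L$ are tacitly localized at $p$. Write $f_j$ and $s_j$ for effective covers and slices. Choose generators $\mathbb L=\Z_{(p)}[x_1,x_2,\dots]$ with $x_{p^i-1}=v_i$ and with the other $x_i$ mapping to zero in $BP_*$. We use two more results.
\begin{enumerate}
\item[(S1)] $\MGL/(x_1,x_2,\dots)=H\Z$ and $s_j\MGL=\Sigma^{2j,j}H\mathbb L_j$ \cite{Ho}.
\item[(S2)] $s_0\one=H\Z$. For $j>0$, the slice $s_j\one$ is a finite sum of spectra $\Sigma^{2j-s,j}H\Z/p^r$ with $0\le s\le j$ \cite{Le,RSO}.
\end{enumerate}
Call an effective spectrum $E$ \emph{admissible} if each $s_jE$ lies in the thick subcategory generated by $\Sigma^{0,j}H\Z$. All the spectra to which we apply the next result are admissible.

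\begin{proposition}[after \cite{CF}]\label{nearby}
There is an exact, lax symmetric monoidal functor $\Phi$ from admissible spectra to $\MS_V$, with natural multiplicative maps $E(Y_C)\to\Phi(E)(Y)$. It commutes with $\Sigma^{2,1}$, and it satisfies $\Phi(H\Z)=\bZ$ and $\Phi(E)=\lim_N\Phi(E/f_NE)$.
\end{proposition}

\begin{proof}
The category $\MS_V$ is a symmetric monoidal localization of the category of lax $\mathbb P^1$-spectra in presheaves of spectra on smooth $V$-schemes \cite[\S1]{AI}. An object $E\in\SH(C)$ gives a lax spectrum with levels $Y\mapsto(\Sigma^{2n,n}E)(Y_C)$. Hypersheafify each level for the topology of \'etale families which are jointly surjective on special fibres, and then $p$-complete. Call the result $\Phi_0(E)$. All these steps are exact and lax symmetric monoidal.

Let $A$ be the strict henselization of a smooth $V$-scheme at a point of its special fibre. The motivic cohomology group $H^a(A[1/p],\Z/p^m(n))$ agrees with \'etale cohomology for $a\le n$, by the Beilinson--Lichtenbaum theorem \cite{Vo}. We claim that it vanishes for $a>n$. The ring $A$ is a filtered colimit of local rings $A'$ of smooth schemes over discrete valuation rings. If $\pi$ is a uniformizer, the localization sequence places $H^a(A'[1/p],\Z/p^m(n))$ between $H^a(A',\Z/p^m(n))$ and $H^{a-1}(A'/\pi,\Z/p^m(n-1))$. Both vanish for $a>n$ \cite[Corollary 4.4]{Ge}.

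Thus $\Phi_0(H\Z/p^m)$ is the levelwise truncation of nearby cycles. By (P4), so is $\bZ/p^m$. These truncations are compatible with products, so $\Phi_0(H\Z)=\bZ$ as algebras. The same computation gives $\Phi_0(\Sigma^{2j,j}H\Z)=\Sigma^{2j,j}\bZ$. Hence $\Phi_0(E/f_NE)$ lies in $\MS_V$ for admissible $E$. Set $\Phi(E)=\lim_N\Phi_0(E/f_NE)$. This is lax symmetric monoidal, because the $N$-effective spectra form a tensor ideal in the effective ones. Compatibility with $\Sigma^{2,1}$ is checked on slices.
\end{proof}

\subsection{The Nygaard filtration as a completion}
The point of this subsection is that a motive can have Hodge cohomology without having de Rham cohomology.

\begin{lemma}\label{motive}
There is a dualizable $W\in\MS_V$ such that $\Hom(W,\bP)=0$, and such that the complexes $R\Gamma(W,\Omega^b)$ are perfect torsion $O$-complexes which are not all zero.
\end{lemma}

\begin{proof}
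Choose an elliptic curve over $V$ with supersingular reduction, and let $f$ be its quotient map by a finite flat subgroup of order $p$. Then $f_k$ is the Frobenius isogeny. It acts by zero on $H^0(\Omega^1)$, $H^1(\cO)$ and $H^1(\Omega^1)$, and it has rank one on $H^1_{\mathrm{dR}}$. Let $M$ be the cofibre of $\Sigma^\infty_+f$. As super vector spaces, the de Rham cohomology of $M_k$ has dimension $(2|2)$ and its Hodge cohomology has dimension $(3|3)$.

Put $n=3+\lfloor2/(p-1)\rfloor$, and let $\nu$ be the partition with parts $\nu_i=(n+1-i)(p-1)$ for $1\le i\le n$. Let $r$ be its size. The hook lengths in its first column are $p-1,2p-1,\dots,np-1$, so $\nu$ is a $p$-core. Its central idempotent $\varepsilon$ therefore lies in $\Z_{(p)}[\Sigma_r]$.

Let $U$ be a super vector space over $k$ of dimension $(a|b)$. The dimension of $\varepsilon U^{\otimes r}$ is the same as in characteristic zero, as one sees by lifting $U$ to a free $V$-module. By the hook theorem \cite{BR}, it is nonzero exactly when $\nu_{a+1}\le b$. Here $\nu_3>2$ and $\nu_4\le3$. So $\varepsilon$ kills the $r$-th tensor power in dimension $(2|2)$, but not in dimension $(3|3)$.

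Let $W$ be the summand of $M^{\otimes r}/p$ cut out by $\varepsilon$. It is dualizable. By the K\"unneth formula, $W_k$ has zero de Rham cohomology and nonzero Hodge cohomology. By (P3) and Nakayama's lemma, $\bP(W)=0$. The K\"unneth formula then gives $\Hom(W,\bP)=0$.
\end{proof}

Let $L_W$ be Bousfield localization at $W$. It is exact and lax symmetric monoidal. As $W$ is dualizable, $L_W$ commutes with limits, an object $E$ is acyclic exactly when $\Hom(W,E)=0$, and every $\Hom(W,E)$ is local.

\begin{proof}[Proof of Theorem \ref{A}]
The fibre of $\bZ\to\bN$ is $\bP[-1]$, which is acyclic. It remains to show that $\bN$ is local. The K\"unneth formula gives
\[\Hom(W,\bH)\simeq\bigoplus_b\Sigma^{-b,-b}\bH\otimes_OR\Gamma(W,\Omega^b).\]
Since $O$ is a valuation ring of rank one, a nonzero perfect torsion complex has a shift of some $O/a$ as a summand, with $a$ a nonzero nonunit. The module $O/p$ lies in the thick subcategory generated by $O/a$. Hence $\bH/p$ is local, and so is the $p$-complete spectrum $\bH$. In each weight $\bN/t$ has a finite $\sigma$-adic filtration, so $\bN/t$ is a limit of finite extensions of twists of $\bH$. Finally, $\bN$ is $t$-complete.
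\end{proof}

\begin{definition}
The \emph{prismatic form} of an admissible spectrum $E$ is $E^\Delta=L_W\Phi(E)$.
\end{definition}

This functor is exact and lax symmetric monoidal, and $H\Z^\Delta=\bN$. The filtration $\Fil^jE^\Delta=(f_jE)^\Delta$ is complete. We put $\bM=\MGL^\Delta$.

\begin{lemma}\label{coefficients}
\begin{enumerate}
\item The map $(\one^\Delta)^{0,*}(V)\to\Ainf[\sigma,t]/(\sigma t-\xi)$ is an isomorphism. In particular, $\Ainf$, $\sigma$ and $t$ act naturally on every $E^\Delta$.
\item If $y$ is $p$ or one of the $x_i$, then $y$ is null as an $\bM$-linear self-map of $\bM/y$.
\item Let $U$ be smooth and affine. Evaluation at $1$ identifies homotopy classes of $\bM$-linear maps $\bM/t\to(\bM/t)^U$ with $\cO(\widehat U)$. The same holds with $\bN$ in place of $\bM$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By (S2) and (P2), for $j>0$ the group $(\gr^j\one^\Delta)^{a,n}(V)$ vanishes when $a>-j$.

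(2) By (S1) and (P2), $\bM^{*,*}(V)$ is concentrated in even cohomological degrees, and $y$ is a nonzerodivisor on it. So $(\bM/y)^{*,*}(V)$ is also even. The long exact sequence shows that a self-map of $\bM/y$ of even degree is determined by its value on $1$.

(3) Put $Z=(\bM/t)^U$. There is an exact sequence
\[Z^{-1,-1}(V)\to[\bM/t,Z]_{\bM}\to Z^{0,0}(V)\to Z^{0,-1}(V).\]
The $j$-th graded piece contributes $(\bN/t)^{a+2j,n+j}(U)\otimes\mathbb L_j$ to $Z^{a,n}(V)$. By (P2), this vanishes unless $n+j\geq0$ and $a\le n-j$. Hence the outer groups vanish and $Z^{0,0}(V)=\cO(\widehat U)$. For $\bN$ only $j=0$ occurs.
\end{proof}

\subsection{Prismatic Morava $K$-theory}
Fix $h$ and put $w=p^h-1$. Define
\[e=\bigoplus_{a=0}^{w-1}\Sigma^{2a,a}\,\MGL/(x_i:i\ne w).\]
Let $\beta\colon\Sigma^{2,1}e\to e$ be multiplication by $x_w$ on the last summand and the identity on the others. Then $\beta^w=x_w$ and $e/\beta=H\Z$. Consequently $\beta^j$ identifies $\Sigma^{2j,j}e$ with $f_je$. The Betti realization of $e/p$ is $\bigoplus_{a<w}\Sigma^{2a}k(h)$, where $k(h)$ is connective Morava $K$-theory. The law $F$ is classified by the map $\mathbb L\to\Z_{(p)}$ that sends $x_w$ to $1$ and the other $x_i$ to $0$.

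\begin{definition}
For a smooth $V$-scheme $X$, set
\[\cK(X)=\big((e/p)^\Delta[\beta^{-1}]\big)(X),\qquad \bT=e^\Delta/(\sigma,t).\]
\end{definition}

The spectrum $\cK(X)$ has a complete and exhaustive filtration with
\begin{equation}\label{grK}
\gr^j\cK(X)=R\Gamma(\widehat X,\mathcal N^{\ge j}\widehat\Delta\{j\})/p\,[2j],\qquad j\in\Z.
\end{equation}
The operators $\beta\sigma$ and $\beta^{-1}t$ have degrees $2$ and $-2$ on $\cK(X)$, and we denote them again by $\sigma$ and $t$. By Lemma \ref{coefficients}(2), $p$ acts as zero. This gives the module structure of Theorem \ref{B}. Since $\bH$ vanishes in negative weights,
\begin{equation}\label{KT}
\cK(X)/(\sigma,t)\simeq\bT(X)/p.
\end{equation}
The graded pieces of $\bT(X)$ are $R\Gamma(\widehat X,\Omega^j)[j]$ for $j\geq0$. Twisted Hochschild homology has the same graded pieces. Our task is to match the extensions between them.

\section{Comparison}

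\subsection{Formal groups and twisted circles}
Derived rings are animated, as in \cite{MRT}, and we understand elliptic Hochschild homology in this sense. Let $G$ be a formal group law over a ring $R$, and let $H$ be its Cartier dual. Then $\cO(H)$ has a basis $b_0=1,b_1,b_2,\dots$ dual to the powers of the coordinate. A nilpotent element $z$ of an $R$-algebra $B$ defines a character
\begin{equation}\label{character}
\chi_z=\sum_ib_iz^i\colon H_B\to\G_m,\qquad \chi_z\chi_{z'}=\chi_{G(z,z')}.
\end{equation}

We model the twisted circle $BH$ by the simplicial scheme $H^\bullet$. The transpose of multiplication by the coordinate gives an exact sequence of representations $0\to R\to\cO(H)\to\cO(H)\to0$. Hence, for every complex $B$,
\begin{equation}\label{circle}
\Tot(\cO(H^\bullet)\otimes_RB)\simeq B\oplus B\delta,
\end{equation}
with $\delta$ in homotopical degree $-1$. This is the Koszul calculation in \cite[\S2.2]{SST}.

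The $R$-algebra $\HH^G(A)$ corepresents $B\mapsto\Tot\mathrm{Map}(A,\cO(H^\bullet)\otimes_RB)$. It thus comes with an evaluation map $H^\bullet\times\Spec\HH^G(A)\to\Spec A$. It commutes with base change in $R$, and with tensor products and \'etale extensions in $A$. By \eqref{circle}, $\HH^G(R[y])=R[y]\oplus R[y]\,dy\,[1]$. For smooth $A$ one has $\pi_j\HH^G(A)\cong\Omega^j_{A/R}$ \cite{MRT,Mo}. We extend $\HH^G$ to schemes by Zariski descent. For smooth proper schemes it is a perfect $R$-complex.

Consider the law $F_\lambda(x,y)=\lambda^{-1}F(\lambda x,\lambda y)$ over $V[\lambda]$. It is graded, with $\lambda$ in weight $1$ and $x,y$ in weight $-1$. For a smooth $V$-algebra $A$, the graded ring $\HH^{F_\lambda}(A[\lambda])$ has $\pi_j=\Omega^j_A[\lambda]$, with $\Omega_A^j$ in weight $-j$. Setting $\lambda=1$ therefore identifies its part of weight $-j$ with $\tau_{\geq j}\HH^F(A)$.

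Fix $N\geq1$ and put $\Lambda=V[\lambda]/\lambda^N$. From now on, $H$ is the Cartier dual of $F_\lambda$ over $\Lambda$. For a $\Lambda$-algebra $B$, write $\lambda^jB=\lambda^j\Lambda\otimes_\Lambda B$ and $B/\lambda=V\otimes_\Lambda B$. Set $B_A=\HH^{F_\lambda}(A\otimes_V\Lambda)$. Taking parts of weight zero, we get
\begin{equation}\label{rees}
(\lambda^jB_A)_0\simeq\tau_{[j,N-1]}\HH^F(A),\qquad\text{while}\qquad B_A/\lambda\simeq\bigoplus_i\Omega_A^i[i].
\end{equation}

Let $\ell$ be the fibre of the cotangent complex of $H/\Lambda$ at the identity. It is connective, and $\pi_0\ell$ is generated by the classes of the $b_i$ with $i\geq1$. Modulo $\lambda$, the ring $\cO(H)$ is a divided power algebra. It has generators $y_i=b_{p^i}$ and a regular sequence of relations $y_i^p-pu_iy_{i+1}$, with $u_i$ a unit. Thus
\begin{equation}\label{colie}
\ell/\lambda\simeq Vb_1\oplus\bigoplus_{i\geq1}V/p.
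\end{equation}
It follows that $\Lambda b_1\to\ell$ is an \emph{isogeny}, meaning that it has an inverse up to a power of $p$. As $\mathrm{LSym}^j$ is homogeneous, $\Lambda b_1^j\to\mathrm{LSym}^j\ell$ is an isogeny too.

\subsection{Integration over the twisted circle}
We will evaluate $\bT$ on the twisted circle. Put $\bT_N=\bT/\Fil^N$. Extend $A\mapsto\bT_N(\Spec A)$ from smooth to animated $V$-algebras by left Kan extension and $p$-completion, and then to simplicial affine derived schemes $S$ by totalization. Call the result $T_N(S)$. It has a finite filtration with
\[\gr^jT_N(S)=\Tot R\Gamma(S,L\Omega^j_{S/V})^\wedge_p[j],\qquad 0\le j<N.\]

\begin{lemma}\label{operators}
The functor $T_N$ has the following structure.
\begin{enumerate}
\item There is a natural filtered map $m\colon T_N(S)\to T_N(S\times\mathbb A^1)$ which on graded pieces is multiplication by the coordinate $y$. If $S$ lies over a discrete ring $B$, the substitutions $y\mapsto b$ make $\pi_*T_N(S)$ a $B$-module. An element of $V$ acts as any of its lifts to $\Ainf$ does.
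\item A line bundle $\cL$ on $S$ defines a natural operator $c(\cL)$, which raises the filtration by one and induces multiplication by the Hodge class $c_1(\cL)$ on graded pieces. On homotopy groups these operators are $B$-linear, commute with each other, and satisfy $c(\cL\otimes\cL')=F(c(\cL),c(\cL'))$.
\item The filtration on $T_N(S)[1/p]$ splits.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By Lemma \ref{coefficients}(3), $y$ determines a map $\bM/t\to(\bM/t)^{\mathbb A^1}$. Tensor it over $\bM$ with $(e/f_Ne)^\Delta/\sigma$ to obtain $m$. On graded pieces $\bM$ acts through $\bN$, so the uniqueness statement for $\bN$ shows that $m$ induces multiplication by $y$. The same uniqueness, for $U=\mathbb A^2$ and $U=\Spec V$, gives the module axioms and the last assertion.

(2) On smooth schemes, $c(\cL)$ is $\beta$ times the first Chern class in $\MGL^{2,1}$ of the generic fibre. The stack $\mathrm{Pic}$ is left Kan extended from smooth algebras \cite[Proposition A.0.4]{EHKSY}, and the Kan extensions are sifted colimits. So Chern classes, their action on the twists of $\bT_N$, and the identities between them extend to $S$. They commute with $m$, because $m$ is $\bM$-linear and commutes with $\beta$.

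Modulo $f_N\MGL$, the class $c_1(\cL\otimes\cL')$ is given by a finite truncation of the universal formal group law. For $i\ne w$, the module $(e/f_Ne)^\Delta$ has $\bM/x_i$ as a tensor factor, so $x_i$ acts as zero by Lemma \ref{coefficients}(2). The element $x_w$ acts as $\beta^w$. This gives the formula.

(3) The elements $\beta^j$ and the unit of $H\Z$ give maps in $\SH(C)$
\[e/f_N\longleftarrow\bigoplus_{j<N}(\Sigma^{2j,j}\one)/f_N\longrightarrow\bigoplus_{j<N}\Sigma^{2j,j}H\Z.\]
By (S2), both are isogenies on every slice. Since $\sigma$ and $t$ are defined over $\one^\Delta$, the construction of $T_N(S)$ is an exact functor of each of these spectra. It therefore turns both maps into filtered isogenies.
\end{proof}

For an animated $\Lambda$-algebra $B$, define
\[Q(B)=T_N(H^\bullet\times_\Lambda\Spec B).\]

\begin{lemma}\label{graded}
For $j<N$, the spectrum $\gr^jQ(B)$ has a natural finite filtration whose pieces are the $p$-completions of
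\[(\Lambda\oplus\Lambda\delta)\otimes_\Lambda\mathrm{LSym}^a\ell\otimes_\Lambda L\Omega^b_{B/V}[b],\qquad a+b=j.\]
The piece with $b=0$ is the top quotient. In particular, each $\Fil^jQ$ is $(-1)$-connective and preserves sifted colimits, as a functor to $p$-complete spectra. Moreover,
\[\pi_{-1}\gr^jQ(B)=\delta\cdot\pi_0(\mathrm{LSym}^j\ell\otimes_\Lambda B)^\wedge_p.\]
\end{lemma}

\begin{proof}
The transitivity triangle filters the forms on $H^n\times\Spec B$ with pieces $L\Omega^a_{H^n/\Lambda}\otimes_\Lambda L\Omega^b_{B/V}$. As $H$ is commutative, the structure maps of $H^\bullet$ are homomorphisms. Invariant forms thus give a cosimplicial equivalence
\[L\Omega^a_{H^\bullet/\Lambda}\simeq\cO(H^\bullet)\otimes L{\textstyle\bigwedge^a}(\ell^{\oplus\bullet}).\]
The totalization of the second factor is a finite limit, since $\bigwedge^a$ has degree $a$. By d\'ecalage it is $\mathrm{LSym}^a(\ell)[-a]$. Conclude by the Eilenberg--Zilber theorem and \eqref{circle}.
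\end{proof}

Project to the piece with $b=0$, reduce modulo $\lambda$, and take the coefficient of $\delta b_1^j$, using \eqref{colie}. This defines a natural map
\[\kappa_j\colon\gr^jQ(B)\to(B/\lambda)^\wedge_p[-1].\]
The following proposition is the main step in the comparison. It is where the formal group of $e$ is matched with the formal group of the circle.

\begin{proposition}\label{integral}
There is a filtered map
\[{\textstyle\int}\colon\Fil^jQ(B)\to(\lambda^jB)^\wedge_p[-1],\]
natural in $B$, which induces $\kappa_j$ on graded pieces. It commutes with multiplication by each element of $V$, up to natural homotopy.
\end{proposition}

\begin{proof}
Suppose first that $B$ is a polynomial or truncated polynomial $\Lambda$-algebra in finitely many variables, and let $\widehat B$ be its $p$-completion. The group $\pi_{-1}Q(B)$ is a derived $p$-complete $B$-module, hence a $\widehat B$-module. Let $P(B)$ be its quotient by $p$-power torsion, with the image filtration. By connectivity, $\pi_{-1}\gr^jQ(B)$ surjects onto $\gr^jP(B)$. By Lemma \ref{operators}(3) and the isogenies after \eqref{colie},
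\begin{equation}\label{rational}
\gr^jP(B)[1/p]=\widehat B[1/p]\cdot\delta b_1^j,\qquad 0\le j<N.
\end{equation}

\emph{Step 1: Chern operators.} Put $B'=B[x]/x^n$. By Lemma \ref{graded}, the map $B'\otimes_BP(B)\to P(B')$ is surjective on each step of the filtration. By \eqref{rational} it is bijective. The character $\chi_x$ of \eqref{character} defines a line bundle $\cL_x$ on $H^\bullet\times\Spec B'$. The operator $c(\cL_x)$ is $B'$-linear. Letting $n$ grow, we can therefore write it as
\[a(x)=\sum_{i\geq1}a_ix^i,\]
with $\widehat B$-linear operators $a_i$ on $P(B)$ that are natural in $B$.

Each $a_i$ raises the filtration by one. The relative form $d\log\chi_x$ is invariant, with value $\sum_i(db_i)x^i$ at the identity. So $a_i$ acts on graded pieces as multiplication by $b_i$. (If the sign convention for $c_1$ requires it, replace $\cL_x$ by its inverse.) Apply Lemma \ref{operators}(2) and \eqref{character} over $B[x,y]/(x^n,y^n)$. We find that the $a_i$ commute and that
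\[a(F_\lambda(x,y))=F(a(x),a(y)).\]
After inverting $p$, a homomorphism of formal group laws is determined by its linear term. Hence
\begin{equation}\label{exp}
a(x)=\exp_F\big(a_1\lambda^{-1}\log_F(\lambda x)\big).
\end{equation}

\emph{Step 2: a rational functional.} Choose a lift $\tilde\delta\in P(\Lambda)$ of $\delta$. By \eqref{rational}, the elements $a_1^j\tilde\delta$ with $j<N$ form a basis of $P(B)[1/p]$ over $\widehat B[1/p]$, and $a_1^N=0$. Define a linear map, natural in $B$, by
\[\rho\colon P(B)[1/p]\to\widehat B[1/p],\qquad\rho(a_1^j\tilde\delta)=\lambda^j.\]
Since $\lambda^N=0$, we have $\rho\circ a_1=\lambda\rho$. Substituting $\lambda$ for $a_1$ in \eqref{exp} gives the series $\lambda x$. Therefore
\begin{equation}\label{kill}
\rho\circ a_i=0\qquad\text{for }i\geq2.
\end{equation}

\emph{Step 3: integrality.} For every $r$, the monomials $\delta b_{i_1}\cdots b_{i_j}$ generate $\pi_{-1}\gr^jQ(B)$ modulo $p^r$. For large $r$, the submodule $\widehat B\,\delta b_1^j$ contains all multiples of $p^r$. So these monomials generate $\pi_{-1}\gr^jQ(B)$ over $\widehat B$. By descending induction, $\Fil^jP(B)$ is spanned by the elements $a_{i_1}\cdots a_{i_s}\tilde\delta$ with $s\geq j$. By \eqref{kill}, $\rho$ sends such an element to $\lambda^s$ or to $0$. Hence
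\[\rho(\Fil^jP(B))\subset\lambda^j\widehat B.\]
The induced map $\pi_{-1}\gr^jQ(B)\to\widehat B/\lambda$ is $\widehat B$-linear, sends $\delta b_1^j$ to $1$, and has torsion-free target. It therefore equals $\pi_{-1}\kappa_j$.

\emph{Step 4: extension.} A map from a $(-1)$-connective spectrum to one concentrated in degree $-1$ is the same as a map on $\pi_{-1}$. So $\rho$ defines $\int$, together with the required homotopies, on polynomial $\Lambda$-algebras. Both sides preserve sifted colimits, so these data extend to all animated $B$.
\end{proof}

\subsection{The Hodge specialization}
We now combine integration with the evaluation map.

\begin{theorem}\label{hodge}
For smooth $V$-algebras $A$ there is a natural filtered equivalence
\[T_N(\Spec A)\simeq\tau_{<N}\HH^F(A)^\wedge_p.\]
It commutes with multiplication by each element of $V$, up to natural homotopy.
\end{theorem}

\begin{proof}
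Pulling back along evaluation and integrating gives a filtered map
\[D_A\colon T_N(\Spec A)\to Q(B_A)\xrightarrow{\ \int\ }(B_A)^\wedge_p[-1],\]
where the target has the $\lambda$-adic filtration. By \eqref{rees}, $\pi_j\gr^jD_A$ is a map $\Omega_A^j\to\Omega_A^{j+1}$, with $p$-completions understood. We claim that it is the de Rham differential, up to sign.

Since $\gr^j\int=\kappa_j$, we may work modulo $\lambda$. There $H$ is dual to the additive group, and $\delta$ is the class of the cocycle $b_1$. We must pull back forms along evaluation, take forms relative to $B_A/\lambda$, and project $\ell/\lambda$ to $Vb_1$. All three operations are multiplicative. A function $f$ goes to $f+\delta\,df$; this is how $\pi_1(B_A/\lambda)$ is identified with $\Omega^1_A$.

The form $df$ goes to $\pm b_1\,df$. By naturality it suffices to check this for $A=V[y]$ and $f=y$. In that case $\pi_2(B_A/\lambda)=0$, so there is no term involving $\delta$. Evaluation is given by the $1$-cocycle $b_1\,dy\in\pi_1(\cO(H)\otimes B_A/\lambda)$, whose relative differential is $db_1\otimes dy$. Consequently
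\[f\,df_1\cdots df_j\longmapsto\pm(f+\delta\,df)\,b_1^j\,df_1\cdots df_j.\]
The coefficient of $\delta b_1^j$ is $\pm df\,df_1\cdots df_j$, with a sign depending only on $j$. This proves the claim.

We have $B_{A[y]}=B_A\otimes_\Lambda B_{V[y]}$. Setting $y=0$ and taking the coefficient of $dy$ defines a $\Lambda$-linear map $B_{V[y]}\to\Lambda[1]$, hence a map $q\colon B_{A[y]}[-1]\to B_A$. Consider the composite
\[T_N(\Spec A)\xrightarrow{m}T_N(\Spec A[y])\xrightarrow{D_{A[y]}}(B_{A[y]})^\wedge_p[-1]\xrightarrow{q}(B_A)^\wedge_p\longrightarrow\tau_{<N}\HH^F(A)^\wedge_p,\]
where the last map is projection to weight zero. By \eqref{rees}, it is filtered for the Postnikov filtration on the target. On $\gr^j$ it is a self-map of $(\Omega_A^j)^\wedge_p[j]$, given by
\[\omega\longmapsto y\omega\longmapsto\pm(dy\wedge\omega+y\,d\omega)\longmapsto\pm\omega.\]
It is therefore an equivalence. Each of its factors commutes with multiplication by elements of $V$.
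\end{proof}

\begin{proof}[Proof of Theorem \ref{B}(1)]
Take $N>\dim(X/V)$. Then $\bT(X)=\bT_N(X)$, and Zariski descent gives $\bT(X)\simeq\HH^F(X)^\wedge_p$. Reduce modulo $p$ and use \eqref{KT}. Linearity follows from Lemma \ref{operators}(1) and the equality $V/p=O/p$.
\end{proof}

\section{Morava $K$-theory and elliptic Hochschild homology}

We turn to the other specialization of $\cK$, and then to the inequality.

\begin{proof}[Proof of Theorem \ref{B}(2)]
Let $d$ be the relative dimension of $X$. By (P2) and (P3), the complexes $R\Gamma(\widehat X,\mathcal N^{\geq j}\widehat\Delta\{j\})/p$ are perfect over $O^\flat$. For $j\le0$ they are identified with each other by $t$. For $j\geq d$ they are identified by $\sigma$, because $\bN/\sigma$ in weight $j$ has a complete filtration by the $\Omega^i$ with $i\geq j$. So their amplitude is bounded independently of $j$. By \eqref{grK}, only finitely many graded pieces contribute to each $\pi_m\cK(X)$, which is therefore finitely presented. As $\sigma t=\xi$, its rank depends only on the parity of $m$. We may thus take $m$ large, so that $\pi_m\cK(X)=\pi_m\Fil^d\cK(X)$.

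Put $E=\Sigma^{2d,d}e/p$, with its $\beta$-adic filtration, indexed by $j\geq d$. Let $E^{\mathrm{top}}$ be its Betti realization. There are filtered maps
\[E^{\mathrm{top}}(X(\C))\longleftarrow E(X_C)\longrightarrow\Fil^d\cK(X).\]
All three filtrations are finite in each degree. For the middle one, this is because $(\Sigma^{2j,j}e)(X_C)$ is $(j-d)$-connective.

For $j\geq d$, mod $p$ motivic cohomology of $X_C$ in weight $j$ agrees with \'etale cohomology. This follows from the Beilinson--Lichtenbaum theorem, since affine varieties of dimension $d$ over $C$ have cohomological dimension at most $d$. Betti realization induces the usual comparison with singular cohomology \cite{Le}. Hence the left map is an equivalence.

The same bound on cohomological dimension gives $R^a\psi\,\mu_p^{\otimes j}=0$ for $a>d$. By (P4) and proper base change, for $j\geq d$ the right map induces an isomorphism
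\[H^a(X_C,\Z/p(j))\otimes_{\mathbb F_p}C^\flat\cong H^a(\widehat X,\mathcal N^{\geq j}\widehat\Delta\{j\}/p)\otimes_{O^\flat}C^\flat.\]
The spectral sequence of $\Fil^d\cK(X)$ is $O^\flat$-linear, so we get such an isomorphism on every page. The rank of $\pi_m\Fil^d\cK(X)$ is therefore the length of $\pi_mE^{\mathrm{top}}(X(\C))$. For large $m$ this group is
\[\bigoplus_{a=0}^{w-1}K(h)^{2d+2a-m}(X(\C)).\]
Since $K(h)_*=\mathbb F_p[v_h^{\pm1}]$ with $|v_h|=2w$, its length is the required dimension.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
We may assume that $R$ is finitely generated. Its localization at the kernel of $R\to k$ is dominated by a discrete valuation ring with the same fraction field. Take for $V_0$ the completion of that ring. Both $C$ and $\C$ have the cardinality of the continuum, so we can choose $C\cong\C$ compatibly with the two embeddings of $R$. The dimension of $\HH^\G$ is unchanged by field extensions, and formal groups of height $h$ over an algebraically closed field are isomorphic. So we may assume that $R=V$, that $k$ is its residue field, and that $\G$ is given by $F$.

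For a finitely presented $O^\flat$-module $M$, let $\gen M$ be its minimal number of generators. This number is subadditive in extensions. It does not increase on passing to finitely presented subquotients, because a finitely generated submodule of $(O^\flat)^n$ is free of rank at most $n$.

Write $Z=\cK(X)$ and $Y=Z/\sigma$. By the preceding proof, $\pi_mY=0$ for $m\gg0$, and $t\colon\pi_mZ\to\pi_{m-2}Z$ is bijective for $m\ll0$. For $m\ll0$, it follows that
\[\pi_mZ/\xi\,\pi_mZ=\pi_mZ/\sigma\,\pi_{m-2}Z\subset\pi_mY,\]
and hence $\operatorname{rank}\pi_mZ\le\gen\pi_mY$. The exact sequences $\pi_{m+2}Y\xrightarrow{t}\pi_mY\to\pi_m(Y/t)$ give, by descending induction,
\[\gen\pi_mY\le\sum_{i\geq0}\gen\pi_{m+2i}(Y/t).\]
By Theorem \ref{B}(1), $\pi_i(Y/t)=\HH_i^F(X_{V/p})$. A minimal free model of the perfect complex $\HH^F(X_{V/p})$ has rank $\dim_k\HH_i^F(X_k)$ in degree $i$. So $\gen\pi_i(Y/t)\le\dim_k\HH_i^F(X_k)$. Together with Theorem \ref{B}(2), this proves both inequalities.

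The last assertion follows by a standard Bockstein argument. Let $u_0=p,u_1,\dots,u_{h-1}$ be the usual regular parameters of $\pi_0E_h$. Let $M_i$ be the cohomology of $X(\C)$ with coefficients in $E_h/(u_0,\dots,u_{i-1})$. It is a finitely generated module over $R_i=E_h^*/(u_0,\dots,u_{i-1})$; let $r_i$ be its total rank. Let $J_i\subset M_i$ be the $u_i$-power torsion. Localizing the Bockstein sequence at the prime $(u_i)$ shows that $r_i\le r_{i+1}$, with equality only if $J_i$ vanishes at that prime. Now $r_0$ is the sum of the Betti numbers and $r_h=\dim K(h)^*(X(\C))$. So our hypothesis forces all the $r_i$ to be equal.

The module $M_h$ is free. Suppose that $M_{i+1}$ is free. The image of $J_i$ in $M_i/u_i\subset M_{i+1}$ is torsion over $R_{i+1}$, hence zero. Thus $J_i=u_iJ_i$, and $J_i=0$. Then $M_i/u_i=M_{i+1}$, so $M_i$ is free. By induction, $M_0$ is free.
\end{proof}

The formal group of an elliptic curve has height one or two. This gives the following consequence for the fibres of TMF-Hochschild homology.

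\begin{corollary}
Let $X$ and $k$ be as in Theorem \ref{C}, and let $\mathcal E$ be an elliptic curve over $k$. Then
\[\dim_k\HH_*^{\widehat{\mathcal E}}(X_k)\geq
\begin{cases}\dim K(1)^*(X(\C))&\text{if $\mathcal E$ is ordinary,}\\ \dim K(2)^*(X(\C))&\text{if $\mathcal E$ is supersingular.}\end{cases}\]
If $\mathcal E$ is supersingular and the left side is the sum of the Betti numbers, then the elliptic cohomology of $X(\C)$ attached to the universal deformation of $\mathcal E_{\bar k}$ is free.
\end{corollary}

\begin{proof}
Apply Theorem \ref{C} to $\widehat{\mathcal E}$. By the Serre--Tate theorem, the elliptic cohomology theory in the last assertion is a Morava $E$-theory of height two.
\end{proof}

\begin{remark}\label{strict}
For every $h$, the bound of Theorem \ref{C} can be smaller than the dimension of Hodge cohomology. Let $X$ be the quotient of a smooth complete intersection over $V$ by a free action of $\mu_p$, chosen so that $X_k$ approximates $B\mu_p$ in degrees at most $2p^h$, as in \cite[Theorem 1.2]{ABM}. It carries a line bundle $\cL$ with $\cL^{\otimes p}$ trivial and with $c_1(\cL)^{p^h}\ne0$ in the Hodge cohomology of $X_k$.

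By Lemma \ref{operators}(2), the operator $[p]_F(c(\cL))$ vanishes. Modulo $p$, it is a unit multiple of $c(\cL)^{p^h}$. Applying it to $1\in\pi_0(\bT(X)/p)$ shows that $c_1(\cL)^{p^h}$ is a boundary in the spectral sequence of $\bT(X)/p$. By Theorem \ref{hodge}, it is also a boundary in the Hochschild--Kostant--Rosenberg spectral sequence of $\HH^F(X_k)$, which therefore does not degenerate. For $h=1$ this is the example of \cite{ABM}. For the pages on which differentials can first occur, see \cite{Mu}.
\end{remark}

\end{document}
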